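\documentclass[a4paper, reqno]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label=(\alph*), font=\normalfont}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{convention}{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\UK}{\mathcal{U}_K}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
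\DeclareMathOperator{\gm}{gm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Var}{Var}

\title{Universal quadratic forms over fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{universal quadratic form, quadratic lattice, totally real number field, Kitaoka's Conjecture, root discriminant, entropy}
\subjclass[2020]{11E12, 11E20, 11H06, 11R27, 11R80, 94A17}

\begin{document}

\begin{abstract}
We prove that for every $r$, the totally real number fields that admit a universal quadratic form in $r$ variables have bounded degree. The result is unconditional and covers non-classical forms and non-free lattices. In particular, only finitely many fields of odd degree admit a universal quaternary form, and a given form is universal over only finitely many fields.
\end{abstract}

\maketitle

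\section{Introduction}

By Lagrange's theorem, four squares suffice to represent every positive integer, and Maass \cite{Ma} found that three suffice over $\Q(\sqrt5)$. Siegel \cite{Si} then showed that sums of squares are universal over no other totally real field. This raised the question of how many variables are needed when arbitrary coefficients are allowed.

Let $K$ be a totally real number field, $\OK$ its ring of integers, and $\OK^+$ the set of totally positive elements of $\OK$. A totally positive definite form $\sum_{i\le j}\alpha_{ij}x_ix_j$ with $\alpha_{ij}\in\OK$ is \emph{universal} if it represents all of $\OK^+$, and \emph{classical} if $2\mid\alpha_{ij}$ for $i<j$. Universal forms exist over every $K$ by \cite{HKK}. Kitaoka conjectured in the early 1990s that only finitely many fields have a classical universal form in three variables.

For fields of a fixed degree, much is known about the number of variables. It is unbounded over real quadratic fields \cite{BK} and, by a recent result of Yatsyna \cite{Ya2}, in every degree $d\ge2$; see also \cite{KYZ,Ol,Ya1}. Only finitely many real quadratic fields have a universal form of rank at most $7$ \cite{KKP}, while infinitely many have one of rank $8$ \cite{Ki}. Kala--Yatsyna \cite{KY} proved Kitaoka's Conjecture in each fixed degree.

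Results for all degrees at once have concerned rank three. Kala--Kramer--Kr\'asensk\'y \cite{KKK} proved Kitaoka's Conjecture for fields of odd discriminant, and Kala--Kominers--Oller--Yatsyna \cite{KKOY} built on their work to prove it in full. These proofs split off $\langle1\rangle$ and analyze the remaining binary form. To our knowledge, the literature contains no bound on the degree for any rank $r\ge4$. We obtain one for every rank.

\begin{theorem}\label{Th:main}
For every positive integer $r$ there is $d_0(r)$ such that no totally real number field of degree at least $d_0(r)$ admits a universal quadratic lattice of rank at most $r$, classical or not.
\end{theorem}

In other words, the minimal rank of a universal form tends to infinity with the degree. Thus every finiteness theorem for a fixed rank and a fixed degree now holds without the restriction on the degree. Three such consequences follow; the second is the natural form of Kitaoka's Conjecture in odd degrees, where universal ternary forms do not exist for local reasons.

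\begin{corollary}\label{Cor:main}\leavevmode
\begin{enumerate}
\item Only finitely many totally real number fields admit a universal ternary lattice.
\item Only finitely many totally real number fields of odd degree admit a universal quaternary lattice.
\item A given positive definite lattice over a totally real number field $F$ is universal over only finitely many totally real number fields $K\supset F$.
\end{enumerate}
\end{corollary}

Let us describe the strategy. We embed a quadratic lattice in Euclidean space, rescale each real place separately, and ask how well a Gaussian vector can be recovered from its class modulo the lattice. Write $\delta$ for the root discriminant of $K$. If the lattice is universal, then it has many short vectors, and recovery already fails at variance of order $\sqrt\delta$ (Section \ref{Sec:universality}). The covolume suggests that it should fail only at variance $\delta/(2\pi e)$, the threshold of Poltyrev \cite{Po}. After passing to a suitable sublattice (Section \ref{Sec:sublattice}), we turn this discrepancy into a contradiction, using that the space of rescalings modulo units is a compact torus.

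There are two cases. When $\delta\to\infty$, an approximate comparison is enough, and it follows from a differential inequality (Section \ref{Sec:large}). The harder case is that of bounded $\delta$, which occurs in class field towers. Here the constants matter. In Section \ref{Sec:bounded} we prove a rigidity theorem which shows that the volume prediction is asymptotically exact, and we deduce that $\delta$ cannot stay above $60$. (The method stops at $(2\pi e(\sqrt2-1))^2=50.04\ldots$) This contradicts Odlyzko's unconditional discriminant bound. The proofs of Theorem \ref{Th:main} and Corollary \ref{Cor:main} are summarized in Section \ref{Sec:Proof}.

The principle that symmetry forces a code to achieve capacity is due to Kudekar et al.\ \cite{KM+}; in our setting, the units provide the symmetry. The last step of the rigidity theorem resembles the treatment of conditional measures by Katok--Spatzier \cite{KS}. Other borrowed ideas are credited where they appear.

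Our proof uses compactness and gives no explicit value of $d_0(r)$. It would be interesting to know how fast the minimal rank grows with the degree.

\section{Preliminaries}\label{Sec:prelim}

Throughout, $K$ is a totally real number field of degree $d$, discriminant $\Delta$, and root discriminant $\delta=\Delta^{1/d}$. We index the coordinates of $\R^d$ by the embeddings $\sigma\colon K\to\R$ and view $K$ inside $\R^d$. Products, exponentials, and logarithms of vectors are taken coordinatewise. We write $\e_\sigma$ for the standard basis, $\one=\sum_\sigma\e_\sigma$, and $|\cdot|_1$ for the $\ell^1$-norm. The symbol $|\cdot|$ denotes the Euclidean norm of a vector or a matrix. For $T\in\R^d$, put $\gm(T)=\prod_\sigma|T_\sigma|^{1/d}$. Let $\OK^\vee$ be the codifferent, and
\[
\mu=\min\{\gm(\xi)\mid 0\ne\xi\in\OK^\vee\}\ge1/\delta .
\]

Let $\UK^+$ be the group of totally positive units, $\UK^2$ the group of squares of units, and $\Gamma=\log\UK^+$. The \emph{level} of $u\in\R^d$ is $\frac1d\sum_\sigma u_\sigma$. The vectors of level $t$ modulo $\Gamma$ form a compact torus $\T_t$, which we equip with its invariant probability measure. We write $\partial_\sigma=\partial/\partial u_\sigma$ and $\partial_t=\sum_\sigma\partial_\sigma$.

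A \emph{quadratic lattice} is a finitely generated torsion-free $\OK$-module $L$ with a map $Q\colon L\to\OK$ such that $Q(\alpha v)=\alpha^2Q(v)$ and $b(v,w)=Q(v+w)-Q(v)-Q(w)$ is bilinear. Note that $b$ takes values in $\OK$ and $b(v,v)=2Q(v)$. The lattice is \emph{universal} if $Q(L)\supset\OK^+$.

\begin{convention}
All quadratic lattices are totally positive definite. They need not be classical or free.
\end{convention}

We need the following known results.

\begin{theorem}\label{Th:known}\leavevmode
\begin{enumerate}
\item \textup{(\cite{Od})} We have $\delta\ge 60.8-o(1)$ as $d\to\infty$. \label{known-Odlyzko}
\item \textup{(\cite[Ch.~XVI, \S1]{La})} The regulator of $K\neq\Q$ is at most $\Delta^C$ for an absolute constant $C$. \label{known-regulator}
\item \textup{(\cite[Thm.~3.2]{DK+})} If $K$ admits a universal lattice of rank $r\ge2$, then $|\UK^+/\UK^2|\le2r-2$. \label{known-units}
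\end{enumerate}
\end{theorem}

Let $M$ be a quadratic lattice of rank $k$, and put $n=kd$. The forms $\sigma\circ b$ identify $M\otimes_\Z\R$ with the Euclidean space $\R^n=\bigoplus_\sigma\R^k$. For $u\in\R^d$, set
\[
M_u=\{(e^{-u_\sigma}v_\sigma)_\sigma\mid v\in M\}\subset\R^n .
\]
This lattice depends only on $u$ modulo $\Gamma$. As $b$ is integral, $\covol(M_u)\ge(e^{-t}\sqrt\delta)^{n}$ at level $t$. We use the same notation for $M=\OK\subset\R^d$, where equality holds.

By \emph{noise} we mean a random vector $z\in\R^n$ whose coordinates are independent standard Gaussians. Only in Subsections \ref{Subsec:rigidity} and \ref{Subsec:positive}, and only for $M=\OK$, we also allow \emph{exponential noise}, whose coordinates have density $e^{-y}$ on $(0,\infty)$. We write $f$ for the density of the noise in any dimension. Let $0<\theta<1$, let $\tilde z$ be an independent copy of $z$, and let $B$ have independent coordinates equal to $0$ with probability $\theta$ and to $1$ otherwise. Then
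\begin{equation}\label{eq:decomp}
\sqrt{1-\theta^2}\,z+\theta\tilde z\quad\text{(Gaussian noise)},\qquad Bz+\theta\tilde z\quad\text{(exponential noise)}
\end{equation}
has the same law as $z$.

Let $x=z\bmod M_u$, and let $q(x)=\covol(M_u)\sum_{v\in M_u}f(z+v)$ be its density with respect to the invariant probability measure. Clearly $\Prob(q(x)<\eta)\le\eta$. Given $x$, the vector $z$ is discrete, and its value has conditional probability $e^{-F(z)}$, where
\[
F(z)=\log\sum_{v\in M_u}\frac{f(z+v)}{f(z)} .
\]
Our two basic quantities are the conditional entropy and the deviation of $x$ from uniformity,
\[
h(M,u)=H(z\mid x)=\E F(z)\ge0,\qquad h^*(M,u)=\E\log q(x)\ge0 .
\]
Comparing the definitions, at level $t$ we have
\begin{align}
h(M,u)-h^*(M,u)&\le kd\bigl(t-\tfrac12\log\tfrac{\delta}{2\pi e}\bigr)&&\text{for Gaussian noise},\label{eq:RRG}\\
h(\OK,u)-h^*(\OK,u)&=d\bigl(t+1-\tfrac12\log\delta\bigr)&&\text{for exponential noise}.\label{eq:RRE}
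\end{align}
Knowing $x$ is the same as knowing $e^uz\bmod M$. By \eqref{eq:decomp}, increasing $u_\sigma$ amounts to adding independent noise to $e^uz$. Hence $h$ increases and $h^*$ decreases in each $u_\sigma$. The formulas for $F$ and $h$ also make sense for sublattices of smaller rank, and they do not depend on the ambient space.

For Gaussian noise, let $m=\E[z\mid x]$, and let $S$ be the covariance matrix of $z$ given $x$, with $k\times k$ blocks $S_{\sigma\tau}$. Put $P=\E S$ and $P_\sigma=\E S_{\sigma\sigma}$. The eigenvalues of $P_\sigma$ lie in $(0,1]$. Direct differentiation in $z$ gives
\[
m=-\nabla\log q,\qquad \nabla F=z-m,\qquad \nabla m=I-S .
\]

\begin{lemma}\label{Lemma:Gauss}
For Gaussian noise, the following hold.
\begin{enumerate}
\item $\partial_\sigma h=\tr P_\sigma$ and $\partial_\sigma h^*=\tr P_\sigma-k$. \label{Gauss-h}
\item $\partial_\sigma P_\sigma=2\E S_{\sigma\sigma}^2-2P_\sigma$, and $\partial_\tau P_\sigma=2\E S_{\sigma\tau}S_{\tau\sigma}$ for $\tau\ne\sigma$. \label{Gauss-P}
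\item $\E|S-P|^2\le\partial_t\tr P$ and $\Var F\le n$. \label{Gauss-var}
\item For sublattices $M,N$ of a lattice and fixed $u$, we have $h(M)+h(N)\le h(M\cap N)+h(M+N)$. \label{Gauss-super}
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinates $e^uz$, the density $q$ solves the heat equation in the block $\tau$ with time $s=e^{2u_\tau}$. Integration by parts gives the standard identities
\[
\frac{\partial h^*}{\partial s}=-\frac12\E|\nabla_\tau\log q|^2,\qquad
\frac{\partial}{\partial s}\E[\nabla_i\log q\,\nabla_j\log q]=-\E\langle\nabla_\tau\nabla_i\log q,\nabla_\tau\nabla_j\log q\rangle .
\]
As $\E mm^{\mathsf T}=I-P$ and $\nabla m=I-S$, rescaling yields \ref{Gauss-h} and \ref{Gauss-P}.

For \ref{Gauss-var}, let $m=\sum_{j\ge1}m_j$ be the Hermite expansion. Then
\[
\sum_j(j-1)\E|m_j|^2=\E|I-S|^2-\E|m|^2=\E\tr S^2-\tr P=\tfrac12\partial_t\tr P,
\]
whereas $\E|S-P|^2=\sum_{j\ge2}j\,\E|m_j|^2$. The Gaussian Poincar\'e inequality gives $\Var F\le\E|z-m|^2\le n$.

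Finally, $h(N)-h(M\cap N)=H(z\bmod M_u\mid z\bmod N_u)$. This can only increase if we condition on $z\bmod(M+N)_u$ instead, and it then becomes $h(M+N)-h(M)$.
\end{proof}

\section{Consequences of universality}\label{Sec:universality}

We count totally positive integers by means of
\[
Z(T)=\sum_{\alpha\in\OK^+}\exp\Bigl(-\sum_\sigma\frac{\sigma(\alpha)}{T_\sigma}\Bigr),\qquad T\in\R_{>0}^d .
\]
The next result converts short vectors into entropy, and the value of its constant will be important. The proof uses Eldan's stochastic localization \cite{El}; see \cite{Za} for a related lower bound on Gaussian widths.

\begin{proposition}\label{Prop:theta}
Let $\rho=(\sqrt2-1)/2$. For every quadratic lattice $L$ and every $u$,
\[
h(L,u)\ge\log\sum_{v\in L_u}e^{-\rho|v|^2}.
\]
In particular, if $L$ is universal, then $h(L,u)\ge\log Z\bigl((1+\sqrt2)e^{2u}\bigr)$.
\end{proposition}

\begin{proof}
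Denote the right-hand side by $\Theta$, and choose $v\in L_u$ with probability $e^{-\rho|v|^2-\Theta}$. Let $y_s=sv+W_s$, where $W$ is an independent Brownian motion in $\R^n$. Put
\[
\hat v_s=\E[v\mid y_s],\qquad \gamma(s)=\E|v-\hat v_s|^2,\qquad D(s)=H(v\mid y_s)-\Theta .
\]
Conditioning on $y_s$ is the same as conditioning on the path up to time $s$. We have $D(0)=\rho\gamma(0)$ and $D(s)\to-\Theta$ as $s\to\infty$, and $D'=-\gamma/2$ by the I--MMSE formula \cite{GSV}.

Poisson summation gives $\sum_{v\in L_u}e^{-\rho|v-c|^2}\le e^\Theta$ for every $c\in\R^n$. Taking $c=\hat v_s$ in Gibbs' inequality, we get $D(s)\le\rho\gamma(s)$. Choose $s_0$ with $D(s_0)=2\rho D(0)$. Since $1-4\rho^2=4\rho$,
\[
J^2:=\int_0^{s_0}\gamma^2\,ds\ge-\frac2\rho\int_0^{s_0}DD'\,ds=\frac{D(0)^2-D(s_0)^2}{\rho}=4\rho^2\gamma(0)^2 .
\]
The innovation process $y_s-\int_0^s\hat v_{s'}\,ds'$ is a Brownian motion. Therefore
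\[
z=\frac1J\int_0^{s_0}\gamma(s)\,(dy_s-\hat v_s\,ds)
\]
is a standard Gaussian vector. It satisfies $\E\langle z,v\rangle=J$ and $H(v\mid z)\ge H(v\mid y_{s_0})$. As $F(z)=\log\sum_{v\in L_u}e^{\langle z,v\rangle-|v|^2/2}$, Gibbs' inequality for the law of $v$ given $z$ yields
\[
\E F(z)\ge H(v\mid z)+\E\langle z,v\rangle-\tfrac12\E|v|^2\ge\Theta+\bigl(2\rho^2+2\rho-\tfrac12\bigr)\gamma(0)=\Theta .
\]
For the last claim, a vector representing $\alpha$ has squared length $2\sum_\sigma e^{-2u_\sigma}\sigma(\alpha)$ in $L_u$, and $1/(2\rho)=1+\sqrt2$.
\end{proof}

To use this, we need many totally positive integers. We start with an estimate in the style of Frolov \cite{Fr}. Let $g(y)=ye^{-y}$ for $y>0$ and $g(y)=0$ otherwise.

\begin{lemma}\label{Lemma:Frolov}
There is an absolute constant $C_0\geq1$ such that for all $y\in\R^d$ and $T\in\R_{>0}^d$ with $\gm(T)\ge C_0/\mu$,
\[
\frac12\le\Bigl(\frac{\sqrt\delta}{\gm(T)}\Bigr)^d\sum_{\alpha\in\OK}\prod_\sigma g\Bigl(\frac{y_\sigma+\sigma(\alpha)}{T_\sigma}\Bigr)\le\frac32 .
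\]
In particular, $Z(2T)\ge\frac12(\gm(T)/\sqrt\delta)^d$.
\end{lemma}

\begin{proof}
By Poisson summation, the middle expression differs from $1$ by at most
\[
\sum_{0\ne\xi\in\OK^\vee}\prod_\sigma(1+T_\sigma^2\xi_\sigma^2)^{-1}\le C_0^{-d/2}\sum_{\xi\in\OK^\vee}\prod_\sigma(1+T_\sigma^2\xi_\sigma^2)^{-3/4}.
\]
Each half-open unit cube contains at most one point $T\xi$, so the last sum is at most $C^d$ with $C$ absolute. Take $C_0$ large. The last claim follows from $g(y)\le e^{-y/2}$.
\end{proof}

Next we show that universality forces $\mu$ to be large. Bounding ranks by means of the codifferent goes back to Yatsyna \cite{Ya1}, and we count vectors by the polynomial method, as in \cite{RS}.

\begin{lemma}\label{Lemma:mu}
If $K$ admits a universal lattice $L$ of rank $r\ge2$, then $\mu\ge c\,\delta^{-1/2-C/d}$, where $c,C>0$ depend only on $r$.
\end{lemma}

\begin{proof}
Choose $\xi\in\OK^\vee$ with $\gm(\xi)=\mu$. The signatures of units form a subgroup of index $|\UK^+/\UK^2|\le2r$ in $\{\pm1\}^d$, by Theorem \ref{Th:known}\ref{known-units}. So after multiplying by a unit, we may assume that $\xi$ is positive outside a set $J$ of at most $\log_2(2r)$ places.

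Put $\|v\|^2=\sum_\sigma|\xi_\sigma||v_\sigma|^2$, and let $v_J$ be the part of $v$ at the places in $J$. The form $Q_\xi(v)=\Tr_{K/\Q}(\xi Q(v))$ is $\Z$-valued on $L$, and
\[
\|v\|^2-2\|v_J\|^2\le2Q_\xi(v)\le\|v\|^2 .
\]
Moreover, $\|v\|^2\ge2d/\delta$ for nonzero $v\in L$ by the AM--GM inequality.

Let $s$ be a positive integer. Split the vectors of $L$ with $\|v\|^2\le2s$ into at most $(Cs\delta)^C$ classes so that $\|v_J-w_J\|^2<1/\delta$ within each class. Distinct vectors of one class satisfy $Q_\xi(v-w)\in\{1,\dots,4s\}$. Hence the polynomials $X\mapsto\prod_{j=1}^{4s}(Q_\xi(X-v)-j)$ on $\R^{rd}$, with $v$ in a given class, are linearly independent. Thus each class has at most $\binom{rd+8s}{rd}$ elements. Now take $T_\sigma=C_0/|\xi_\sigma|$ in Lemma \ref{Lemma:Frolov}. By universality,
\[
\frac12\Bigl(\frac{C_0}{\mu\sqrt\delta}\Bigr)^d\le Z(2T)\le\sum_{s\ge1}(Cs\delta)^C\binom{rd+8s}{rd}e^{-(s-1)/(2C_0)}\le C_1^d\,\delta^C
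\]
with $C_1=C_1(r)$, where we used $\sum_j\binom{n+j}{n}\theta^j=(1-\theta)^{-n-1}$.
\end{proof}

\section{Choosing a sublattice}\label{Sec:sublattice}

The entropy of a lattice may come from a sublattice of smaller rank, which may moreover vary with $u$. The following variant of the Harder--Narasimhan filtration isolates one sublattice, together with a region of the torus whose boundary is small.

\begin{lemma}\label{Lemma:sublattice}
Let $L$ have rank $r$, let $a>0$, and suppose that $h(L,u)\ge4r^2a$ on a subset of $\T_{t_0}$ of measure at least $\frac12$. Then there are a nonzero $K$-subspace $V\subset KL$ and a nonzero function $\varphi\colon\T_{t_0}\to[0,1]$ such that:
\begin{enumerate}
\item $\varphi$ is $(2r/a)$-Lipschitz for $|\cdot|_1$, and $\{\varphi>0\}$ has measure at most $2(r+1)\int\varphi$. \label{sub-phi}
\item Wherever $\varphi(u)>0$, the lattice $M=L\cap V$ satisfies
\begin{equation}\label{eq:gap}
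h(M,u)-h(M\cap V',u)\ge a\quad\text{for every $K$-subspace }V'\subsetneq KM .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For a subspace $V$ of dimension $j$, put
\[
G_V(u)=h(L\cap V,u)-aj(2r+1-j),\qquad G=\sup_VG_V,\qquad\varphi_V=\max\bigl(0,1-(G-G_V)/a\bigr).
\]
All $G_V$ are $r$-Lipschitz by Lemma \ref{Lemma:Gauss}\ref{Gauss-h}. If neither of $V,V'$ contains the other, then Lemma \ref{Lemma:Gauss}\ref{Gauss-super} gives $G_{V\cap V'}+G_{V+V'}\ge G_V+G_{V'}+2a$, and so $\varphi_V$ and $\varphi_{V'}$ are never both positive. Thus at each $u$, at most $r+1$ of the $\varphi_V$ are positive, and one of them equals $1$.

Where $h(L,u)\ge4r^2a$, we have $G\ge2a$ and hence $\varphi_{\{0\}}=0$. So $\sum_{V\ne0}\int\varphi_V\ge\frac12$, while the measures of the sets $\{\varphi_V>0\}$ sum to at most $r+1$. Therefore some $\varphi=\varphi_V$ with $V\neq0$ is nonzero and satisfies \ref{sub-phi}. Finally, $aj(2r+1-j)$ increases by at least $2a$ at each step from $j=0$ to $j=r$, which gives \eqref{eq:gap}.
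\end{proof}

We extend $\varphi$ to $\R^d/\Gamma$ by making it constant in the direction $\one$. We write $\av{\cdot}_t$ for the average over $u\in\T_t$ with weight $\varphi/\int\varphi$, and over a uniformly chosen $\sigma$ if one occurs.

Condition \eqref{eq:gap} allows us to use the integrality of Gram determinants.

\begin{lemma}\label{Lemma:Gram}
Fix $r$ and $\ve>0$, and let $d$ be sufficiently large. Let $M$ have rank $k\le r$ and satisfy \eqref{eq:gap} at $u$ with $a\ge\ve d$. Put $T_\sigma=\det(e^{2u_\sigma}P_\sigma)$. Then, with $C=C(r)$:
\begin{enumerate}
\item $\gm(T)\ge1/C$. \label{Gram-norm}
\item At least $e^{a/(3k)}$ elements $\beta\in\OK^+\cup\{0\}$ satisfy $\sum_\sigma\sigma(\beta)/T_\sigma\le Cd$. \label{Gram-count}
\item $h^*(M,u+s\one)\le1$ for $s\ge\log\delta+C$. \label{Gram-smooth}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z,z'$ be conditionally independent samples of the noise given $x$, and let $v\in M$ correspond to $z'-z\in M_u$. Then $v_\sigma$ has mean zero and covariance $2e^{2u_\sigma}P_\sigma$. Given $z$, the probability of $v\in V'$ is $e^{F'(z)-F(z)}$, where $F'$ is the function $F$ for $M\cap V'$. By \eqref{eq:gap}, Lemma \ref{Lemma:Gauss}\ref{Gauss-var}, and Chebyshev's inequality, $\Prob(v\in V')=o(1)$ uniformly for proper subspaces $V'$. Likewise $F(z')\ge a/2$ with probability $1-o(1)$, and so
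\begin{equation}\label{eq:spread}
\Prob(v\in\mathcal B)\le o(1)+|\mathcal B|e^{-a/2}\quad\text{for every finite set }\mathcal B\subset M.
\end{equation}

Take independent copies $v_0,\dots,v_k$ of $v$. Let $\beta_i\in\OK^+\cup\{0\}$ be the Gram determinant, with respect to $b$, of the $k$ vectors other than $v_i$. Then $\E\sigma(\beta_i)=2^kk!\,T_\sigma$. By Markov's inequality, the following hold together with probability at least $\frac12$: the vectors $v_1,\dots,v_k$ are linearly independent over $K$, their squared lengths in $M_u$ are at most $Cd$, and all $\beta_i$ satisfy the inequality in \ref{Gram-count}.

On this event, $1\le\gm(\beta_0)\le C\gm(T)$, which proves \ref{Gram-norm}. Further, $v_0=\sum_{i\ge1}c_iv_i$ with $c_i^2=\beta_i/\beta_0$ by Cramer's rule. So if $N$ is the number of elements in \ref{Gram-count}, then $v_1,\dots,v_k$ leave at most $(2N)^k$ possibilities for $v_0$. Now \eqref{eq:spread} gives $(2N)^k\ge\frac13e^{a/2}$, proving \ref{Gram-count}.

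Finally, a nonzero vector of the dual lattice of $M_u$ is $e^uw$ for some $w\in KM$ with $b(w,M)\subset\OK^\vee$. Some $b(w,v_i)$ with $i\geq1$ is nonzero, so $1/\delta\le\gm(b(w,v_i))\le|e^uw|\sqrt{C/d}$. After enlarging $C$, the nonzero vectors $w'$ of the dual of $M_{u+s\one}$ therefore have length at least $\sqrt n$. By a packing argument, at most $(1+2j)^n$ of them have length at most $j\sqrt n$. Hence $q\le1+\sum_{w'}e^{-2\pi^2|w'|^2}\le2$, and \ref{Gram-smooth} follows.
\end{proof}

\section{Fields of large root discriminant}\label{Sec:large}

The goal of this section is the following theorem.

\begin{theorem}\label{Th:large}
Let $r\ge2$. There is no sequence of totally real fields with $d\to\infty$ and $\delta\to\infty$, each of which admits a universal lattice of rank $r$.
\end{theorem}

We will compare the growth of $\log\det P_\sigma$ with the decay of $h^*$. Put
\[
X_\sigma=\tr\bigl(P_\sigma^{-1}\E S_{\sigma\sigma}^2\bigr),\qquad Y_\sigma=\sum_{\tau\ne\sigma}\tr\bigl(P_\sigma^{-1}\E S_{\sigma\tau}S_{\tau\sigma}\bigr).
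\]
Both are nonnegative, and by Lemma \ref{Lemma:Gauss}\ref{Gauss-P},
\begin{equation}\label{eq:logdet}
\partial_\sigma\log\det P_\sigma=2(X_\sigma-k),\qquad\partial_t\log\det P_\sigma=2(X_\sigma-k)+2Y_\sigma .
\end{equation}

\begin{lemma}\label{Lemma:local}
For every $\ve>0$ there is $C=C(k,\ve)$ such that
\[
k-\tr P_\sigma\le Y_\sigma+\ve X_\sigma+\ve+C\tr(P_\sigma-P_\sigma^2).
\]
\end{lemma}

\begin{proof}
It suffices to prove the inequality without the last term when $\tr(P_\sigma-P_\sigma^2)$ is small enough. In this proof, $o(1)$ refers to this trace tending to $0$. Let $e_1,\dots,e_k$ be an orthonormal eigenbasis of $P_\sigma$. Each eigenvalue $\lambda_i$ is $o(1)$ or $1-o(1)$.

Fix one of the eigenvectors $e$, with eigenvalue $\lambda$. Put $\zeta=\langle z-m,e\rangle$ and $\bar\zeta=\E[\zeta\mid z_\sigma]$. Then $\E\zeta^2=\lambda$ and $\nabla\zeta=Se$. The Poincar\'e inequality in the blocks $\tau\ne\sigma$ gives
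\begin{equation}\label{eq:Poinc}
\lambda\le\sum_{\tau\ne\sigma}\E|S_{\tau\sigma}e|^2+\E\bar\zeta^2 .
\end{equation}
Expand $\bar\zeta$ in the orthonormal Hermite polynomials $H_\beta(z_\sigma)$ for the basis $e_i$. The terms of degree at most $1$ contribute $\lambda^2$ to $\E\bar\zeta^2$. Those of degree above $1/\ve$ contribute at most $\ve\E|\nabla\bar\zeta|^2\le\ve\E|S_{\sigma\sigma}e|^2$. We claim that each of the remaining terms contributes $o(\lambda)$.

Choose $i$ with $\beta_i>0$, and with $\lambda_i=o(1)$ if possible. Let $\beta'$ be $\beta$ with $\beta_i$ lowered by one, and let $\chi=\E[H_{\beta'}\mid x]$. Integration by parts and the Cauchy--Schwarz inequality give
\[
(\E\zeta H_\beta)^2\le\bigl(\E\langle Se,e_i\rangle\chi\bigr)^2\le\lambda\,\E\bigl[\langle Se_i,e_i\rangle\chi^2\bigr].
\]
Both $\langle Se_i,e_i\rangle$ and $\chi$ are bounded in every $L^p$, so it is enough to show that one of them is $o(1)$ in $L^1$. This is clear if $\lambda_i=o(1)$. Otherwise, $\beta'_j>0$ for some $j$ with $\lambda_j=1-o(1)$, and then $\|\nabla_jq\|_{L^1}=\E|\langle m,e_j\rangle|\le\sqrt{1-\lambda_j}=o(1)$. For every multi-index $\gamma$, we have
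\[
\|\nabla^\gamma q\|_{L^1}=\sqrt{\gamma!}\;\E\bigl|\E[H_\gamma\mid x]\bigr|\le\sqrt{\gamma!}.
\]
Repeated use of Landau's inequality $\|\nabla_l\psi\|_{L^1}^2\le4\|\psi\|_{L^1}\|\nabla_l^2\psi\|_{L^1}$ now gives $\|\nabla^{\beta'}q\|_{L^1}=o(1)$, i.e., $\E|\chi|=o(1)$. This proves the claim.

Dividing \eqref{eq:Poinc} by $\lambda$ and summing over the eigenbasis, we get $k\le Y_\sigma+\tr P_\sigma+\ve X_\sigma+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{Th:large}$]
Assume that such a sequence exists, with universal lattices $L$. Put $\Lambda=\log\delta$ and $t_0=(\frac14+\frac1{16r})\Lambda$. Lemma \ref{Lemma:mu} gives $C_0/\mu\le\delta^{1/2+o(1)}$. So by Proposition \ref{Prop:theta} and Lemma \ref{Lemma:Frolov}, we have $h(L,u)\ge d\Lambda/(8r)-1$ on all of $\T_{t_0}$. Apply Lemma \ref{Lemma:sublattice} with $a=d\Lambda/(40r^3)$ to get $\varphi$ and a lattice $M$ of rank $k$. All quantities below refer to $M$.

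Let $u\in\T_{t_0}$ with $\varphi(u)>0$, and let $T$ be as in Lemma \ref{Lemma:Gram}. Then $\gm(T)\ge\sqrt\delta$. Indeed, otherwise we enlarge $T$ so that $\gm(T)=\max(\sqrt\delta,C_0/\mu)$. Lemma \ref{Lemma:Frolov} with $y=T$ then bounds the number of elements in Lemma \ref{Lemma:Gram}\ref{Gram-count} by $e^{O(d)}\delta^{o(d)}$, which is less than $e^{a/(3k)}$. Thus
\begin{equation}\label{eq:start}
-\frac1d\sum_\sigma\log\det P_\sigma(u)\le2kt_0-\frac\Lambda2 .
\end{equation}

Let $t_1=t_0+\Lambda+C$ with $C$ from Lemma \ref{Lemma:Gram}; all integrals below are over $[t_0,t_1]$. The derivative $\partial_\sigma-\frac1d\partial_t$ is tangent to $\T_t$. Integrating by parts and using Lemma \ref{Lemma:sublattice}\ref{sub-phi}, we get for any smooth functions $G_\sigma$ on $\R^d/\Gamma$
\begin{equation}\label{eq:stationary}
\av{\partial_\sigma G_\sigma}_t=\frac1d\,\frac{d}{dt}\av{G_\sigma}_t+O\Bigl(\frac1{d\Lambda}\sup_{u\in\T_t,\ \varphi(u)>0}\ \frac1d\sum_\sigma|G_\sigma(u)|\Bigr).
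\end{equation}

First take $G_\sigma=\log\det P_\sigma\le0$. By \eqref{eq:logdet} and \eqref{eq:start}, the supremum is $O(\Lambda)$ on $[t_0,t_1]$. Therefore $\int\av{X_\sigma-k}_t\,dt=O(\Lambda/d)=o(\Lambda)$. Using \eqref{eq:logdet} and \eqref{eq:start} again,
\[
\int\av{Y_\sigma}_t\,dt\le kt_0-\frac\Lambda4+o(\Lambda).
\]
Next take $G_\sigma=\tr P_\sigma$. This gives $\int\av{\E\tr S_{\sigma\sigma}^2-\tr P_\sigma}_t\,dt=o(1)$. Since
\[
\tr(P_\sigma-P_\sigma^2)=\E|S_{\sigma\sigma}-P_\sigma|^2-(\E\tr S_{\sigma\sigma}^2-\tr P_\sigma),
\]
Lemma \ref{Lemma:Gauss}\ref{Gauss-var} shows that $\int\av{\tr(P_\sigma-P_\sigma^2)}_t\,dt\le k+o(1)$.

We now integrate Lemma \ref{Lemma:local}. By Lemmas \ref{Lemma:Gauss}\ref{Gauss-h} and \ref{Lemma:Gram}\ref{Gram-smooth}, for every fixed $\ve>0$,
\[
\frac1d\av{h^*}_{t_0}\le\frac1d+\int\av{k-\tr P_\sigma}_t\,dt\le kt_0-\frac\Lambda4+\ve(k+1)\Lambda+o(\Lambda).
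\]
On the other hand, \eqref{eq:RRG} gives $\frac1d\av{h^*}_{t_0}\ge k(\Lambda/2-t_0)-O(1)$. Together, $\frac14-\frac k{8r}\le\ve(k+1)+o(1)$. As $k\le r$, this is false for small $\ve$.
\end{proof}

\section{Fields of bounded root discriminant}\label{Sec:bounded}

In this section we impose the following assumption, and $o(\cdot)$ refers to the sequence in it.
\begin{equation}\label{Assum}
\fbox{\parbox{0.85\textwidth}{$K$ runs through a sequence of totally real number fields such that $d\to\infty$ and $\delta$ is bounded.}}\tag{$\star$}
\end{equation}
We will prove the next theorem at the end of the section.

\begin{theorem}\label{Th:bounded}
Suppose \eqref{Assum} and fix $r$. Then only finitely many fields in the sequence admit a universal lattice of rank $r$.
\end{theorem}

\subsection{Rigidity}\label{Subsec:rigidity}
For each field, let $M$ be either a quadratic lattice of a fixed rank $k$ with Gaussian noise, or $\OK$ with exponential noise (and $k=1$). Let $p$ be a probability density on $\R^d/\Gamma$ such that, for a fixed $\kappa$,
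\begin{equation}\label{eq:TV}
\int|p(u+w)-p(u)|\,du\le\kappa\,\frac{|w|_1}d\quad\text{for all }w\in\R^d .
\end{equation}
Choose independently a uniform place $\sigma$, a point $u$ with density $p$, and the noise $z$. For these $\sigma$ and $u$, let $\pi$ be the conditional law of $z_\sigma$ given $x=z\bmod M_u$. It is a random probability measure on $\R^k$ whose mean has density $f$. Hence the laws of $\pi$ form a tight sequence.

\begin{theorem}\label{Th:rigidity}
Suppose \eqref{Assum} and \eqref{eq:TV}. Every subsequential limit in law of $\pi$ is almost surely proportional to $f$ times the Lebesgue measure of an affine subspace of $\R^k$ (possibly a point).
\end{theorem}

We will show that $\pi$, as a function of $z$, hardly depends on $u_\sigma$. Fix a Lipschitz function $\psi\colon\R^k\to[-1,1]$, and put
\[
G_\sigma(u,z)=\E[\psi(z_\sigma)\mid z\bmod M_u],\qquad\Phi_\sigma(u,z)=\sqrt{p(u)}\,G_\sigma(u,z).
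\]
In the Hilbert space $L^2(du\otimes f\,dz)$, where $w\in\R^d$ acts by translating $u$, define
\[
R_\sigma(w)=\langle\Phi_\sigma(\cdot+w),\Phi_\sigma\rangle,\qquad\varrho_\sigma(w)=\|\Phi_\sigma(\cdot+w)-\Phi_\sigma\| .
\]
The function $R_\sigma$ is positive definite and $\Gamma$-periodic. The function $\varrho_\sigma$ is even and subadditive, $\varrho_\sigma^2=2R_\sigma(0)-2R_\sigma$, and $|R_\sigma(w)-R_\sigma(w')|\le\varrho_\sigma(w-w')$. By \eqref{eq:TV},
\begin{equation}\label{eq:varrho}
\Bigl|\varrho_\sigma(w)-\bigl(\E_{u,z}|G_\sigma(u+w,z)-G_\sigma(u,z)|^2\bigr)^{1/2}\Bigr|\le(\kappa|w|_1/d)^{1/2}.
\end{equation}

\begin{lemma}\label{Lemma:continuity}
There is a nondecreasing function $\omega$ with $\omega(0+)=0$, independent of $K$ and $\sigma$, such that $\varrho_\sigma(w)\le\omega(|w_\sigma|+|w|_1/d)$.
\end{lemma}

\begin{proof}
As $\varrho_\sigma$ is even and subadditive, we may assume that $w\le0$ and that $w$ is supported on $J$, where either $J=\{\tau\mid\tau\ne\sigma\}$ or $J=\{\sigma\}$. Let $0<\theta<1$. Define $z'$ by \eqref{eq:decomp} at the places in $J$, and let $z'=z$ elsewhere. Consider the side information $\Sigma=e^wz'-z$, which for exponential noise also includes the coordinates of $B$ in $J$. Given $\Sigma$, the classes $x=z\bmod M_u$ and $x'=z'\bmod M_{u+w}$ determine each other.

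Given $\Sigma$, the blocks $z_\tau$ are independent, and $z_\tau$ is a translate of $e^{-\gamma_\tau}$ times the standard noise. Here $\gamma_\tau=0$ for $\tau\notin J$, and for $\tau\in J$ the joint density of $z_\tau$ and $z'_\tau$ gives
\[
e^{\gamma_\tau}=\begin{cases}
\bigl(1+\theta^{-2}(e^{|w_\tau|}-\sqrt{1-\theta^2})^2\bigr)^{1/2}&\text{for Gaussian noise},\\
1+(e^{|w_\tau|}-B_\tau)/\theta&\text{for exponential noise}.
\end{cases}
\]
(In the second case, the conditional support is a half-line because $w_\tau\le0$.) By Bernoulli's inequality, in both cases
\begin{equation}\label{eq:gamma}
0\le\E\gamma_\tau\le2|w_\tau|/\theta+\theta\log(3/\theta).
\end{equation}

Suppose that $\sigma\notin J$, and let $G=\E[\psi(z_\sigma)\mid x,\Sigma]$. For fixed $u$, we have $\E G^2=\E\, G_\sigma(u-\gamma,\hat z)^2$, where $\hat z$ is a fresh noise. Both $G_\sigma(u,z)$ and $G_\sigma(u+w,z')$ are conditional expectations of $G$. So the squared $L^2$-distance of each of them from $G$ is a difference of second moments. After averaging over $u$, condition \eqref{eq:TV} bounds both differences by $\kappa(\E|\gamma|_1+|w|_1)/d$.

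Suppose that $J=\{\sigma\}$. Comparing differential entropies, the mutual informations $I(z;\Sigma)$ and $I(z';\Sigma)$ are at most $k\E\gamma_\sigma$. Hence so are $I(z;\Sigma\mid x)$ and $I(z';\Sigma\mid x')$. By Pinsker's inequality, conditioning additionally on $\Sigma$ changes each of $G_\sigma(u,z)$ and $G_\sigma(u+w,z')$ by at most $2k\E\gamma_\sigma$ in squared $L^2$-norm. Also, $\E|\psi(z_\sigma)-\psi(z'_\sigma)|^2=O(\theta)$.

In both cases, \eqref{eq:gamma} yields
\[
\E|G_\sigma(u,z)-G_\sigma(u+w,z')|^2\ll\frac{|w_\sigma|+|w|_1/d}{\theta}+\theta\log\frac3\theta .
\]
The vector $z'$ does not depend on $w$, so the same bound with $w=0$ compares $G_\sigma(u,z)$ with $G_\sigma(u,z')$. The triangle inequality then bounds $G_\sigma(u+w,z')-G_\sigma(u,z')$. Optimizing $\theta$ and using \eqref{eq:varrho} finishes the proof.
\end{proof}

The next step is where the units and the bound on $\delta$ enter.

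\begin{lemma}\label{Lemma:invariance}
Suppose \eqref{Assum}. For every fixed $s\in\R$, we have $\frac1d\sum_\sigma\varrho_\sigma(s\e_\sigma)\to0$.
\end{lemma}

\begin{proof}
We first construct a random unit. Let $w\in\R^d$ be a centered Gaussian vector with covariance $A^2I$. Let $w'$ be a conditionally independent copy of $w$ given $w\bmod\Gamma$, and put $\ell=w'-w\in\Gamma$. By Theorem \ref{Th:known}\ref{known-regulator}, $\Gamma$ has covolume $e^{O(d)}$ in the hyperplane of level $0$. The projection of $w$ to this hyperplane has density at most $A^{1-d}$. So for a large constant $A$, every value of $w'$ has conditional probability at most $e^{-d}/q$, where $q$ is the density of the projection on $\T_0$. Since $\Prob(q<e^{-d/2})\le e^{-d/2}$, each value of $\ell$ has probability at most $2e^{-d/2}$.

Let $\lambda$ be the difference of two independent copies of $\ell$. Then $\Prob(\lambda=0)\to0$ and $\E|\lambda|_1\le4Ad$. If $\lambda\ne0$, then $e^\lambda-1$ is a nonzero element of $\OK$, and so its norm is at least $1$ in absolute value. As $|e^y-1|\le e^{|y|}\min(1,|y|)$, this gives
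\[
\sum_\sigma\log^+\frac1{|\lambda_\sigma|}\le|\lambda|_1 .
\]

Assume that the lemma fails. Along a subsequence, $\varrho_\sigma(s\e_\sigma)\ge c>0$ for at least $cd$ places. In each field, choose one such $\sigma$ with $\E[\log^+(1/|\lambda_\sigma|);\lambda\ne0]\le4A/c$. Along a further subsequence, $\ell_\sigma$ converges in law to some $\ell_\infty$. The limit of $\lambda_\sigma$ has no atom at $0$, and so $\ell_\infty$ has no atoms.

Let a hat denote a vector with its $\sigma$-coordinate replaced by $0$, and put $\bar R(y)=\E R_\sigma(\hat w+y\e_\sigma)$. By Lemma \ref{Lemma:continuity}, moving $\hat w$ by Euclidean distance $\eta\sqrt d$ changes $R_\sigma(\hat w+y\e_\sigma)$ by at most $\omega(\eta)$. Gaussian concentration of measure thus gives $R_\sigma(\hat w+y\e_\sigma)-\bar R(y)\to0$ in probability. By equicontinuity in $y$, this holds uniformly for bounded $y$. The same is true for $\hat w'$. But $\hat w'+\ell_\sigma\e_\sigma=\hat w+\ell$, and $R_\sigma$ is $\Gamma$-periodic. Therefore
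\begin{equation}\label{eq:return}
\E\bigl[\bar R(0)-\bar R(\ell_\sigma)\bigr]\to0 .
\end{equation}

By Bochner's theorem, $R_\sigma(v)=\int\cos\langle\xi,v\rangle\,d\nu(\xi)$ for a measure $\nu$ on $\R^d$ of mass at most $1$. So
\[
\bar R(0)-\bar R(y)=\int(1-\cos y\xi_\sigma)\,e^{-A^2|\hat\xi|^2/2}\,d\nu(\xi).
\]
By Lemma \ref{Lemma:continuity}, the quantity $\int(1-e^{-\eta^2A^2|\xi|^2/2})\,d\nu=\E[R_\sigma(0)-R_\sigma(\eta w)]$ tends to $0$ with $\eta$, uniformly in $K$. Hence the images of $\nu$ under $\xi\mapsto(\xi_\sigma,|\hat\xi|)$ are tight, and we may assume that they converge to a measure $\nu_\infty$ on $\R^2$. By \eqref{eq:return},
\[
\int\E[1-\cos\ell_\infty\xi_1]\,e^{-A^2\xi_2^2/2}\,d\nu_\infty(\xi_1,\xi_2)=0 .
\]
As $\ell_\infty$ has no atoms, $\nu_\infty$ is concentrated on $\xi_1=0$. Thus $\varrho_\sigma(s\e_\sigma)^2=2\int(1-\cos s\xi_\sigma)\,d\nu\to0$, a contradiction.
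\end{proof}

\begin{proof}[Proof of Theorem $\ref{Th:rigidity}$]
Write $a=z_\sigma$, and let $s>0$. Replace $u$ by $u-s\e_\sigma$, keeping $z$ fixed. This multiplies the $\sigma$-block of each lattice vector by $e^s$ and leaves the other blocks unchanged. So $\pi$ is replaced by the measure $\Psi_s(\pi,a)$ obtained as follows: move each point $y$ to $y'=a+e^s(y-a)$, multiply its mass by $f(y')/f(y)$, and normalize. By Lemma \ref{Lemma:invariance} and \eqref{eq:varrho}, for every bounded Lipschitz $\psi$,
\[
\int\psi\,d\Psi_s(\pi,a)-\int\psi\,d\pi\to0\quad\text{in probability}.
\]

From now on, let $(\pi,a)$ denote a subsequential limit in law. The conditional law of $a$ given $\pi$ is still $\pi$, and $\pi$ is carried by the open set $\Omega=\{f>0\}$. The weight $f(y')/f(y)$ is bounded in $y$, locally uniformly in $a$. It is also continuous, except at $y'=0$ in the exponential case; for all but countably many $s$, almost surely $\pi$ has no atom at that point. Hence, almost surely, $\Psi_s(\pi,a)=\pi$ for all $s$ in a fixed countable dense subset of $(0,\infty)$.

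Fix a typical $\pi$, and call $a$ \emph{good} if these identities hold; $\pi$-almost every $a$ is good. Consider the Radon measure $\nu=\pi/f$ on $\Omega$. For good $a$ and $\theta=e^{-s}$, the contraction $c_a(y)=a+\theta(y-a)$ maps $\Omega$ into itself, and the identity says that $\nu\circ c_a$ is a positive multiple of $\nu$. So for good $a$ and $a'$,
\[
\nu(c_ac_{a'}\mathcal B)=\nu(c_{a'}c_a\mathcal B)\quad\text{for all Borel sets }\mathcal B\subset\Omega .
\]
The maps $c_ac_{a'}$ and $c_{a'}c_a$ differ by the translation by $(1-\theta)^2(a-a')$. Their images contain any given compact subset of $\Omega$ when $\theta$ is close to $1$. Letting $\theta\to1$, we see that the distributional derivative of $\nu$ in the direction $a-a'$ vanishes on $\Omega$. Thus $\nu$ is a multiple of the Lebesgue measure of the affine span of the good points.
\end{proof}

\subsection{Totally positive integers}\label{Subsec:positive}
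Lemma \ref{Lemma:Frolov} applies only at scales that are too large for us by a constant factor. We remove this loss by using exponential noise, which has the advantage of being totally positive. Let $U\in(0,1)^d$ have independent uniform coordinates. We will use twice that $\log U$ has level $-1+o(1)$ in probability, and that
\begin{equation}\label{eq:mixture}
\E\bigl[U_\sigma^{-1}g(y/U_\sigma)\bigr]=e^{-y}\quad\text{for }y>0 .
\end{equation}

\begin{lemma}\label{Lemma:expsmooth}
Suppose \eqref{Assum} and fix $\ve>0$. Let $\bar h^*(t)$ be the mean of $h^*(\OK,u)$ over $\T_t$, for exponential noise. Then $\bar h^*(t)=o(d)$ uniformly for $t\ge\frac12\log\delta-1+\ve$.
\end{lemma}

\begin{proof}
First let $t\ge\log(C_0\delta)+2$. By \eqref{eq:mixture}, the noise is $U$ times a vector whose coordinates have density $g$. With probability $1-o(1)$ we have $\gm(e^uU)\ge C_0/\mu$, and then the density of $x$ given $U$ is at most $\frac32$ by Lemma \ref{Lemma:Frolov}. So $\Prob(q(x)>d)=o(1)$. The same lemma and the bound $e^{-y}\le e\,g(1+y)$ for $y\geq0$ give $q\le\frac32e^d$ everywhere. Hence $\bar h^*(t)=o(d)$ for such $t$.

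We may assume that $\ve<1$. Put $t_1=\frac12\log\delta-1+\ve$ and $t_2=\log(C_0\delta)+3$. The uniform density $p$ on the levels in $[t_1,t_2]$ satisfies \eqref{eq:TV}. Let $z,z'$ be conditionally independent samples given $x$. Given $z$, the probability of $z'=z$ is
\[
\covol((\OK)_u)\,f(z)/q(x)\le e^{(1-\ve)d-|z|_1}/q(x),
\]
which tends to $0$ in probability. If $z'\ne z$, then $\gm(z'-z)\ge e^{-t_2}$, and so
\[
\sum_\sigma\log^+\frac1{|z'_\sigma-z_\sigma|}\le t_2d+|z'-z|_1 .
\]
The right-hand side has mean $O(d)$. Therefore a limit of $\pi$ is almost surely not a point mass. By Theorem \ref{Th:rigidity}, $\pi$ converges in probability to the exponential law.

By \eqref{eq:decomp}, we can write $z_\sigma=\Sigma+e^{-1}\tilde z_\sigma$ with $\Sigma$ independent of the exponential variable $\tilde z_\sigma$. Then $I(z_\sigma;\Sigma)=1$, and by \eqref{eq:RRE},
\[
h^*(\OK,u-\e_\sigma)-h^*(\OK,u)=1-\bigl(h(\OK,u)-h(\OK,u-\e_\sigma)\bigr)=1-I(z_\sigma;\Sigma\mid x).
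\]
The law of $\Sigma$ given $z$ depends only on $z_\sigma$, and does so continuously. As mutual information is weakly lower semicontinuous, the mean of $I(z_\sigma;\Sigma\mid x)$ over $\sigma$ and $u$ is at least $1-o(1)$. Since $\bar h^*$ decreases, we get
\[
\frac1d\Bigl(\bar h^*(t_1)-\bar h^*\bigl(t_2-\tfrac1d\bigr)\Bigr)\le\int_{t_1}^{t_2}\Bigl(\bar h^*\bigl(t-\tfrac1d\bigr)-\bar h^*(t)\Bigr)dt=o(1).
\]
By the first paragraph, $\bar h^*(t_1)=o(d)$, and the lemma follows by monotonicity.
\end{proof}

\begin{proposition}\label{Prop:positive}
Suppose \eqref{Assum}, fix $\ve>0$, and let $t\ge\frac12\log\delta+\ve$. Then
\[
\log Z(e^u)\ge d\bigl(t-\tfrac12\log\delta-\ve\bigr)
\]
for all $u\in\T_t$ outside a set of measure $o(1)$.
\end{proposition}

\begin{proof}
Fix a small $\eta>0$, and consider any level $t'\ge\frac12\log\delta-1+\frac\ve2$. By Lemma \ref{Lemma:expsmooth}, we have $h^*(\OK,u)=o(d)$ outside a subset of $\T_{t'}$ of measure $o(1)$, uniformly in $t'$. Take such a $u$. As $\E\log^+q\le h^*+1$, there is a function $0\le q_1\le q$ with $\int q_1\ge\frac12$ and $q_1\le e^{o(d)}$.

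Let $q_2$ be the density of $\eta z\bmod(\OK)_u$. Its Fourier coefficient at a nonzero $\xi\in\OK^\vee$ has absolute value at most
\[
\prod_\sigma(1+\eta^2e^{2u_\sigma}\xi_\sigma^2)^{-1/2}\le(1+\eta^2e^{2t'}\delta^{-2})^{-d/2}\le e^{-cd}
\]
for a constant $c>0$. By Parseval's identity,
\[
(q*q*q_2)(0)\ge(q_1*q_1*q_2)(0)\ge\tfrac14-e^{-cd}\|q_1\|_{L^2}^2\ge\tfrac15 .
\]
The function $q*q*q_2$ is $\covol((\OK)_u)$ times the periodization of a product density, each factor of which is
\[
\int_0^yg(y-s)\,\eta^{-1}e^{-s/\eta}\,ds\le\frac{g(y)}{1-\eta}.
\]
So for $T=e^u$,
\begin{equation}\label{eq:gamma2}
\sum_{\alpha\in\OK^+}\prod_\sigma\frac1{T_\sigma}g\Bigl(\frac{\sigma(\alpha)}{T_\sigma}\Bigr)\ge\frac{(1-\eta)^d}{5\sqrt\Delta}.
\end{equation}

Now let $u\in\T_t$. By Fubini's theorem, for all $u$ outside a set of measure $o(1)$, inequality \eqref{eq:gamma2} holds for $T=e^uU$ with probability at least $\frac12$. Averaging over $U$ and using \eqref{eq:mixture}, we obtain $e^{-td}Z(e^u)\ge(1-\eta)^d/(10\sqrt\Delta)$. It remains to take $\eta$ small in terms of $\ve$.
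\end{proof}

\subsection{Universal lattices}\label{Subsec:universal}
We return to Gaussian noise. To exclude proper subspaces in Theorem \ref{Th:rigidity}, we must pass from the mean $P_\sigma$ to the random matrix $S_{\sigma\sigma}$. We use Borell's reverse hypercontractivity \cite{Bo} in the following form: if $z,z'$ are standard Gaussian vectors with correlation $\theta\in(0,1)$, then
\begin{equation}\label{eq:Borell}
\Prob(z\in\mathcal A,\ z'\in\mathcal B)\ge\bigl(\Prob(z\in\mathcal A)\,\Prob(z'\in\mathcal B)\bigr)^{1/(1-\theta)} .
\end{equation}

\begin{lemma}\label{Lemma:propagation}
Given $k$ and $c,\ve,\eta>0$, there is $c'>0$ with the following property. If all eigenvalues of $P_\sigma(u)$ are at least $c$ and $\ve\le s\le1/\ve$, then at $u+s\one$ all eigenvalues of $S_{\sigma\sigma}$ are at least $c'$ with probability at least $1-\eta$.
\end{lemma}

\begin{proof}
Let $\theta=e^{-s}$ and $z'=\theta z+\sqrt{1-\theta^2}\,\tilde z$. Put $x=z\bmod M_u$ and $x'=z'\bmod M_{u+s\one}$, and denote the corresponding blocks $S_{\sigma\sigma}$ by $S_0$ and $S_1$. Revealing $\tilde z$ and using the law of total covariance, we see that $S_1-\theta^2\E[S_0\mid x']$ is positive semidefinite.

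We have $\E|S_0|^2\le3k^2$. So by the Paley--Zygmund inequality, there is $C=C(k,c)$ such that for each unit vector $e_0$, the event
\[
\mathcal A=\{\langle S_0e_0,e_0\rangle\ge c/2,\ |S_0|\le C\}
\]
has probability at least $1/C$. On $\mathcal A$, we have $\langle S_0e,e\rangle\ge c/4$ for all unit vectors $e$ with $|e-e_0|\le c/(8C)$. Cover the unit sphere by $N=N(k,c)$ such caps.

Assume that with probability greater than $\eta$ there is a unit vector $e=e(x')$ with $\langle S_1e,e\rangle<c'$. Then for one of the caps, the event $\mathcal B$ that $e$ exists and lies in this cap has probability at least $\eta/N$. By \eqref{eq:Borell},
\[
c'\ge\E[\langle S_1e,e\rangle;\mathcal B]\ge\theta^2\,\E[\langle S_0e,e\rangle;\mathcal B]\ge\frac{\theta^2c}4\Bigl(\frac\eta{CN}\Bigr)^{1/(1-\theta)},
\]
which is false for small $c'$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{Th:bounded}$]
Passing to a subsequence, assume that every field has a universal lattice $L$ of rank $r$. By Theorem \ref{Th:known}\ref{known-Odlyzko}, we may assume that $\delta\ge60$. Put $t_0=\frac12\log\frac\delta{2\pi e}$ and $t=2t_0+\log(1+\sqrt2)$. Then
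\[
t-\frac12\log\delta\ge\log\frac{(1+\sqrt2)\sqrt{60}}{2\pi e}>0.09 .
\]
The map $u\mapsto2u+\log(1+\sqrt2)\one$ from $\T_{t_0}$ to $\T_t$ preserves measure. So Proposition \ref{Prop:theta} and Proposition \ref{Prop:positive} (with $\ve=0.04$) give $h(L,u)\ge d/20$ on a subset of $\T_{t_0}$ of measure $1-o(1)$. Apply Lemma \ref{Lemma:sublattice} with $a=d/(80r^2)$ to get $\varphi$ and a lattice $M$, whose rank $k$ we may assume to be constant. All quantities below refer to $M$.

Fix a small $\ve>0$, and let $t_1=t_0+\log\delta+C$ with $C$ from Lemma \ref{Lemma:Gram}. Let $p$ be the probability density proportional to $\varphi$ on the levels in $[t_0+\ve,t_1]$ and zero elsewhere. It satisfies \eqref{eq:TV}: a translation by $w$ changes the level by at most $|w|_1/d$, and its component along the torus is controlled by Lemma \ref{Lemma:sublattice}\ref{sub-phi}, since $a\gg d$.

If $u\in\T_{t_0}$ and $\varphi(u)>0$, then Lemma \ref{Lemma:Gram}\ref{Gram-norm} gives $\frac1d\sum_\sigma\log\det P_\sigma\ge-C_1$ for a constant $C_1$. All eigenvalues of $P_\sigma$ are at most $1$. So for every $\eta>0$, they are at least $e^{-C_1/\eta}$ at all but $\eta d$ places. Now $S_{\sigma\sigma}$ is the covariance of $\pi$, and it passes to limits because the fourth moment of $\pi$ has bounded mean. By Lemma \ref{Lemma:propagation}, every limit of $\pi$ therefore has a nonsingular covariance almost surely. By Theorem \ref{Th:rigidity}, it is the standard Gaussian law on $\R^k$. Consequently,
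\[
\int_{t_0+\ve}^{t_1}\av{k-\tr P_\sigma}_s\,ds=o(1).
\]
Lemmas \ref{Lemma:Gauss}\ref{Gauss-h} and \ref{Lemma:Gram}\ref{Gram-smooth} now give $\av{h^*}_{t_0+\ve}=o(d)$. By \eqref{eq:gap} with $V'=0$ and by \eqref{eq:RRG},
\[
\frac d{80r^2}\le\av{h}_{t_0}\le\av{h}_{t_0+\ve}\le k\ve d+o(d).
\]
This is a contradiction if $\ve<1/(80r^3)$.
\end{proof}

\section{Proofs of main results}\label{Sec:Proof}

\begin{proof}[Proof of Theorem $\ref{Th:main}$]
Assume that there is a sequence of totally real fields with $d\to\infty$, each with a universal lattice of rank at most $r$. Adding orthogonal summands, we may assume that all these lattices have the same rank $r\ge2$. Along a subsequence, either $\delta\to\infty$ or $\delta$ is bounded. The first case contradicts Theorem \ref{Th:large}, and the second contradicts Theorem \ref{Th:bounded}.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{Cor:main}$]
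In each part the rank is fixed, so the degree is bounded by Theorem \ref{Th:main}. For fields of a fixed degree, the three finiteness statements are \cite[Thm.~3]{KY}, \cite[Cor.~13]{KY}, and \cite[Thm.~2]{KY}, respectively.
\end{proof}

\end{document}
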